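\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\OO}{\mathcal O}\newcommand{\MM}{\mathcal M}
\newcommand{\CC}{\mathcal C}\newcommand{\DD}{\mathcal D}
\newcommand{\XX}{\mathcal X}\newcommand{\UU}{\mathcal U}
\newcommand{\LL}{\mathcal L}\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}\newcommand{\cS}{\mathcal S}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\ov}{\overline}\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}\newcommand{\de}{\delta}
\newcommand{\La}{\Lambda}\newcommand{\eps}{\epsilon}
\newcommand{\Fr}{\operatorname{Fr}}\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\rk}{\operatorname{rk}}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\numberwithin{equation}{subsection}
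\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{The canonical model of $\ov M_g$ need not be a moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the canonical model of $\ov M_{78}$ is not a moduli space of curves, even if one allows arbitrary singularities and nonreduced curves. This gives a negative answer to a question of Hassett and Keel. The same holds for the log canonical models of $\ov M_{10}$ over a whole interval of parameters. We also prove that for all large $g\equiv 1 \bmod 4$ the canonical model of $\ov M_g$ is not a moduli space of Gorenstein curves.
\end{abstract}

\maketitle

\centerline{\sc Introduction}

\medskip

In \cite{LP}, Lekili and Polishchuk identify the last of Smyth's compactifications of $\MM_{1,n}$ with a moduli space of $A_\infty$-structures. This is possible because the most degenerate $A_\infty$-structure, the trivial one, still comes from a curve. Smyth's spaces realize log canonical models of $\ov M_{1,n}$ (see \cite{Smyth}), so in genus one these models all parametrize curves. Behind these works lies the corresponding problem in higher genus. For rational $\alpha\in[0,1]$ such that $K+\alpha\de$ is big on $\ov\MM_g$, set
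$$\ov M_g(\alpha)=\operatorname{Proj}\bigoplus_{m\ge0}H^0(\ov\MM_g,\lfloor m(K+\alpha\de)\rfloor).$$
This is a normal projective variety by \cite{BCHM}, and $\ov M_g(0)$ is the canonical model. Hassett and Keel asked whether these varieties, and above all the canonical model, are again moduli spaces of curves (see \cite{Has} and \cite[Sec.\ 5]{AHL}).

The answer is known to be positive for $\alpha>2/3-\eps$ (see \cite{HH,AFS2}), and for all $\alpha$ in genus $2$ and $3$ (see \cite{Has,HL}). For recent work on the program see \cite{AHL,TV}. Alper, Fedorchuk and Smyth \cite{AFS} formulated the general expectation as the {\it modularity principle}: $\ov M_g(\alpha)$ should be the good moduli space of an open substack of the stack of Gorenstein curves.

We show that the answer is negative, and that no enlargement of the class of curves can change this. We work over $\C$. A {\it family of curves} is a flat proper representable morphism with one-dimensional fibers, which may be nonreduced and may have embedded points.

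\medskip

\noindent{\bf Definition.} We say that $X=\ov M_g(\alpha)$ is a {\it moduli space of curves} if there is an algebraic stack $\XX$ of finite type with affine diagonal, with a family of curves $\CC\to\XX$, such that:
\begin{enumerate}
\item $X$ is a good moduli space of $\XX$;
\item there is an open substack $\UU\subset\ov\MM_g$, whose coarse space is mapped isomorphically by the natural birational map onto the complement of a subset of codimension $\ge2$ in $X$, and a morphism $\UU\to\XX$ over $X$ which pulls $\CC$ back to the universal curve.
\end{enumerate}
If the fibers of $\CC$ can be chosen Gorenstein, we say that $X$ is a {\it moduli space of Gorenstein curves}.

\medskip

Condition (2) says only that the general point of each divisor in $X$ keeps its meaning. It holds for a stack as in the modularity principle as soon as the non-nodal curves have codimension $\ge2$ in it, which is the assumption under which the principle is applied in \cite[Sec.\ 2]{AFS}. We do not require $\XX$ to be open in the stack of curves.

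\medskip

\noindent{\bf Theorem A} [=Thm.\ \ref{main-thm}(i)]. {\it The canonical model of $\ov M_{78}$ is not a moduli space of curves. More generally, for $7\le d\le14$ and $g=\binom{d-1}2$, the variety $\ov M_g\bigl(\frac{14-d}{6(d-1)}\bigr)$ is not a moduli space of curves.}

\medskip

\noindent{\bf Theorem B} [=Thm.\ \ref{main-thm}(ii)]. {\it For all sufficiently large $g\equiv1\bmod4$, the canonical model of $\ov M_g$ is not a moduli space of Gorenstein curves.}

\medskip

The phenomenon is not confined to isolated values of $\alpha$.

\medskip

\noindent{\bf Theorem C} [=Thm.\ \ref{flip-thm}]. {\it There is $\alpha_1<4/15$ such that $\ov M_{10}(\alpha)$ is not a moduli space of curves for any $\alpha\in(\alpha_1,4/15]$.}

\medskip

There are two parts to the proof. In Section \ref{forms-sec} we construct pluricanonical forms which do not vanish at plane curves of degree $14$, and similarly for certain five-sheeted covers of elliptic curves. The canonical map then contracts a complete linear system on a surface to a point. In Section \ref{obstruction-sec} we show that this is incompatible with modularity. Locally over a good moduli space, a family of curves has a cohomology class of positive fiber degree and square zero, and $\P^2$ has no such class.

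The closest earlier work is that of Fedorchuk and Jensen \cite{FJ}. They observed that the second Hilbert point of a trigonal curve sees only the ambient scroll, and applied Kempf's theorem to the balanced scroll. Syzygy points were proposed as a route to the canonical model in \cite{DFS}. We use Kempf's theorem in the same way, together with the method of Cornalba and Harris \cite{CH} for passing from invariants to divisors. Our tensors are minors of the Koszul flattenings of \cite{LO}, applied to the apolar cubic of a canonical curve. The relation between this cubic and surfaces containing the curve is known (see \cite{IR,DZ}).

\section{Log canonical forms and curves on surfaces}\label{forms-sec}

\subsection{Two kinds of linear systems}\label{setup-sec}

Recall that $K=13\la-2\de$ and that $\kappa=12\la-\de$ is ample. Thus $K+\alpha\de$ is proportional to $s\la-\de$, where $s=13/(2-\alpha)$.

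Throughout the paper $(S,\OO(C))$ is one of the following pairs.

\smallskip
\noindent (P) $S=\P^2$ and $\OO(C)=\OO(d)$, where $6\le d\le14$.

\noindent (E) $S=E\times\P^1$ and $\OO(C)=\LL\boxtimes\OO(5)$, where $E$ is a general elliptic curve and $b=\deg\LL$ is sufficiently large.
\smallskip

Set $L=K_S(C)$, $V=H^0(S,L)$ and $U=H^0(S,\OO(C))$, and let $g$ be the genus of $C$. In case (P) we have $\dim V=g$ and $L^2=(d-3)^2$. In case (E) we have $g=4b+1$, $\dim V=4b$ and $L^2=6b$.

Let $U^\circ\subset U$ be the set of equations of integral curves that are smooth or have one node, and let $T=U^\circ/\C^*$. A dimension count shows that the equations of non-integral curves have codimension $\ge3$ in $U$. Since $\OO(C)$ is very ample, $U\setminus U^\circ$ has codimension $\ge2$. Hence $U^\circ$ is $2$-connected, and $T$ has the same line bundles and sections as $\P(U)$.

The universal curve over $T$ is a divisor of class $\OO(C)\boxtimes\OO(1)$, with relative dualizing sheaf $L\boxtimes\OO(1)$. Therefore
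\begin{equation}\label{degrees-eq}
\la|_T=\OO(\dim V),\qquad \kappa|_T=\OO(L^2+4g-4).
\end{equation}
So $s_0\la-\de$ has degree zero on $T$, where
$$s_0=\frac{6(d-1)}{d-2}\ \text{ in case (P)},\qquad s_0=\frac{13}2\ \text{ in case (E)}.$$
The rest of this section proves the following result.

\begin{thm}\label{section-thm}
Some positive multiple of $s_0\la-\de$ has a section $\theta$ on $\ov\MM_g$ which vanishes on $\Delta_i$ for all $i\ge1$ and vanishes nowhere on $T$.
\end{thm}

\subsection{Minors of the apolar cubic}\label{minors-sec}

In case (P) set $V^+=V$. In case (E) set $V^+=V\oplus\C\eta$, where $\eta$ is a nonzero $1$-form on $E$. Let $\Fr\to\ov\MM_g$ be the bundle of {\it frames}, i.e., of isomorphisms $V^+\simeq H^0(C,\omega_C)$. Each $F\in U^\circ$ defines a framed curve, by $a\mapsto\Res(a/F)$ for $a\in V$ and $\eta\mapsto\eta|_C$. This gives a map $U^\circ\to\Fr$.

Rescaling the frame on $V$ and on $\eta$ defines the {\it $V$-weight} and the {\it $\eta$-weight} of a section of $\kappa^k$ on $\Fr$. In case (P) the latter is $0$. By \eqref{degrees-eq}, a section of $V$-weight $w$ restricts on $U^\circ$ to a homogeneous polynomial in $F$ of degree
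\begin{equation}\label{F-degree-eq}
k(L^2+4g-4)-w.
\end{equation}
Let us say that a section of $\kappa^k$, where $k>0$, is {\it admissible of type $(k,t)$} if it vanishes over $\Delta_i$ for $i\ge1$, has $V$-weight $k(L^2+4g-4)$ and $\eta$-weight $t$, and is nonzero on $U^\circ$. Products of admissible sections are admissible.

\begin{lem}\label{Kempf-lem}
Theorem \ref{section-thm} holds if there is an admissible section of type $(k,t)$, where $t=0$ in case (P) and $t=11k/2$ in case (E).
\end{lem}

\begin{proof}
The section generates a finite-dimensional representation $\mathbb W$ of $\GL(V^+)$. Evaluation at $F\in U^\circ$ gives a vector $v(F)\in\mathbb W^*$. By \eqref{F-degree-eq}, its component on the sections of $\eta$-weight $j$ is a polynomial in $F$ of degree $j-t$. So the components with $j<t$ vanish, and the component $v$ with $j=t$ is nonzero and independent of $F$.

In case (P) we have $v(F)=v$, and the line $\C v$ is preserved by $G_0=\SL_3$, which acts irreducibly on $V$.

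In case (E) let $G_1\subset\SL(V^+)$ be the torus acting by scalars on $V$ and on $\eta$. The $V$-weight of our section is $22bk=t\dim V$. Hence $G_1$ fixes $v$, and $v$ lies in the closure of $G_1\cdot v(F)$. The line $\C v$ is also preserved by the product of $\SL_2$ and the theta group of $\LL$, which acts irreducibly on $V$. Let $G_0$ be the reductive group generated by this product, rescaled to lie in $\SL(V^+)$, and by $G_1$.

If $v$ were unstable for $\SL(V^+)$, then by Kempf's theorem \cite[Sec.\ 3]{Kempf} the group $G_0$ would lie in the optimal parabolic subgroup, hence in one of its Levi subgroups. So $v$ would be destabilized by a one-parameter subgroup commuting with $G_0$. In both cases every such subgroup fixes $v$. Thus some homogeneous invariant of positive degree is nonzero at $v$, and hence at every $v(F)$.

A power of this invariant descends to a section of $\kappa^a\ot\la^{-a'}$ on $\ov\MM_g$, with $a>0$. This section vanishes on $\Delta_i$ for $i\ge1$ and nowhere on $T$. In particular the line bundle has degree zero on $T$, so it is a multiple of $s_0\la-\de$.
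\end{proof}

To construct admissible sections, fix independent vectors $f_1,f_2\in V$. Outside a subset of codimension $2$ in $\Fr$, the zero scheme $D$ of $f_1$ on the universal curve is finite and flat over $\Fr$. The norm of $f_2|_D$ is a section $R$ of the Deligne pairing $\langle\omega,\omega\rangle=\kappa$, of $V$-weight $4g-4$. Where $R\ne0$ we have the {\it apolar cubic}
$$\Phi(a,a',a'')=\sum_{x\in D}\Res_x\frac{aa'a''}{f_1f_2},\qquad a,a',a''\in V^+.$$
Let $p\ge2$, let $W'$ be a space of dimension $2p-1$ with a volume form, and let $u:W'\to V^+$ be a linear map. The {\it Koszul flattening} of $\Phi$ is the bilinear form on $\La^pW'\ot V$ given by
$$\mu(\xi\ot a,\ \xi'\ot a')=\bigl(\iota_{\Phi(u(\cdot),a,a')}\,\xi\bigr)\wedge\xi',$$
where $\iota$ denotes contraction. Set
$$k=\binom{2p-2}{p-1},\qquad r=kL^2.$$
The flattening of the cube of a linear form $\ell$ has rank $\le k$. Indeed, if $\ell u\ne0$, it is the pull-back of a perfect pairing on $\La^{p-1}(\ker\ell u)$ under $\xi\ot a\mapsto\ell(a)\iota_{\ell u}\xi$.

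\begin{lem}\label{regular-lem}
For every minor $m$ of $\mu$, the section $R^km$ of $\kappa^k$ is regular on $\Fr$ and vanishes over $\Delta_i$ for $i\ge1$.
\end{lem}

\begin{proof}
It suffices to look at the generic points of the divisor $R=0$. The canonical system of an irreducible stable curve has no base points. So this divisor consists of the preimages of the $\Delta_i$, $i\ge1$, and one component dominating $\ov\MM_g$.

At a general point of the latter, $f_1$ and $f_2$ have one common zero, which is a simple zero of $f_1$. Locally $\Phi$ is the sum of a regular form and a unit times $\ell^3/R$, where $\ell$ is the evaluation at this zero of $f_1$. So $\mu$ is the sum of a regular matrix and $R^{-1}$ times a regular matrix of rank $\le k$. Its minors have poles of order $\le k$.

At the generic point over $\Delta_i$, the only common zero is the node. The total space is regular there, and $f_1,f_2$ generate the maximal ideal. Every $a\in V^+$ vanishes at a separating node, so $a/f_2$ is regular on $D$. Hence $\Phi$ is regular, while $R$ vanishes.
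\end{proof}

Now suppose that $u(W')\subset V$. Set $W=\langle f_1,f_2\rangle\oplus W'$, assume that $W\ot\OO_S\to L$ is surjective, and let $M$ be the kernel. It has rank $2p$ and determinant $L^{-1}$. By Serre duality,
$$h:=h^1(S,\La^pM\ot L)=h^1(S,\La^pM\ot K_S).$$
We will use the exact sequence
\begin{equation}\label{Koszul-eq}
0\to\La^pM\to\La^pW\ot\OO\to\La^{p-1}M\ot L\to0.
\end{equation}

\begin{lem}\label{rank-lem}
Assume that the curve $f_1=0$ in $S$ is smooth and that $\Gamma=\{f_1=f_2=0\}$ consists of $L^2$ distinct points. Then at a general $F\in U^\circ$ one has $r-2h\le\rk\mu\le r$. In particular, if $h=0$, there is an admissible section of type $(k,0)$.
\end{lem}

\begin{proof}
Take the residue of the $2$-form $aa'a''/(f_1f_2F)$ along $f_1=0$, and apply the residue theorem on this curve. After trivializing $L$ on $\Gamma$ we get
$$\Phi(a,a',a'')=\sum_{x\in\Gamma}c_x\,a(x)a'(x)a''(x),\qquad a,a',a''\in V,$$
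with all $c_x\ne0$. Let $W'_x\subset W'$ be the hyperplane of vectors vanishing at $x$. Then $\mu$ is the pull-back of a nondegenerate form on an $r$-dimensional space under
$$e:\La^pW'\ot V\to\bigoplus_{x\in\Gamma}\La^{p-1}W'_x,\qquad\xi\ot a\mapsto(a(x)\iota_x\xi).$$
So it is enough to show that the cokernel of $e$ has dimension $\le h$.

Let $A=\bigoplus_jH^0(S,L^j)$. By \eqref{Koszul-eq}, the Koszul homology of $A$ at $\La^{p-1}W\ot A_2$ embeds into $H^1(\La^pM\ot L)$. Since $f_1,f_2$ is a regular sequence on the normal ring $A$, this homology equals that of
$$\La^pW'\ot\ov A_1\to\La^{p-1}W'\ot\ov A_2\to\La^{p-2}W'\ot\ov A_3,\qquad\ov A=A/(f_1,f_2).$$
We have $H^1(L)=H^2(\OO_S)=0$. So the Koszul resolution of $\OO_\Gamma$ shows that $\ov A_2\to\C^\Gamma$ is surjective and $\ov A_3\to\C^\Gamma$ is injective. Hence every element of the target of $e$ lifts to a cycle, and the homology surjects onto the cokernel of $e$.

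If $h=0$, we multiply a nonzero minor of size $r$, which has $V$-weight $r$, by $R^k$.
\end{proof}

\subsection{Case of plane curves}

Let $m=d-3$. By \eqref{Koszul-eq} we have $h=h^0(\La^{p-1}M\ot\OO(m-3))$. So in case (P), Theorem \ref{section-thm} follows from Lemmas \ref{Kempf-lem} and \ref{rank-lem} and the next statement.

\begin{prop}\label{plane-prop}
Let $p=\binom{m-1}2+1$ for $3\le m\le6$, and $p=9$ for $7\le m\le11$. Then for a general linear map $W=\C^{2p+1}\to H^0(\OO(m))$ the Koszul differential
$$\La^{p-1}W\ot H^0(\OO(m-3))\to\La^{p-2}W\ot H^0(\OO(2m-3))$$
is injective.
\end{prop}

We prove this by cutting a triangle into pieces. Attach a general covector $a_v\in W^*$ to each $v\in\Z^2$. With a finite set $Q\subset\Z^2$ we associate the following linear equations on elements $\xi_v\in\La^{p-1}W$:
\begin{equation}\label{cell-eq}
\sum_{v,w\in Q,\ v+w=z}\iota_{a_w}\xi_v=0\qquad\text{for all }z\in\Z^2.
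\end{equation}
We say that a collection of finite sets {\it kills} a finite set $I$ if their equations together have no nonzero solution supported on $I$.

Let $\Sigma_m$ be the set of lattice points $(x,y)$ with $x,y\ge0$ and $x+y\le m$. These index the monomials of degree $m$, and the interior points index those of degree $m-3$. Proposition \ref{plane-prop} says that $\Sigma_m$ kills its interior.

Part (i) of the next lemma is a form of Green's vanishing theorem \cite[Thm.\ 3.a.1]{Green}.

\begin{lem}\label{cell-lem}
(i) If $I\subset Q$, $|I|\le p-1$ and $|Q|-|I|\ge p+2$, then $Q$ kills $I$.

\noindent(ii) Let $\phi:\Z^2\to\Z$ be a function, and let $\mathcal Q$, $\mathcal Q'$ be collections of finite sets. Suppose that each $Q'\in\mathcal Q'$ is the set where $\phi-\ell$ attains its minimum on $Q$, for some $Q\in\mathcal Q$ and some integral linear function $\ell$. If $\mathcal Q'$ kills $I$, then so does $\mathcal Q$.
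\end{lem}

\begin{proof}
(i) For $x\in(\C^*)^2$ set $\xi(x)=\sum x^v\xi_v$ and $a(x)=\sum_{w\in Q}x^wa_w$. The equations say that $\iota_{a(x)}\xi(x)=0$. The values of $\xi$ span a space of some dimension $n\le|I|$, and this space is spanned by the values at $n$ general points $x_1,\dots,x_n$. So it is annihilated by $\iota_{a(x_1)}\cdots\iota_{a(x_n)}$. Varying the $x_i$, we see that it is annihilated by any $n$ contractions from the span of the $a_w$. This span has codimension $c=\max(0,2p+1-|Q|)$ in $W^*$. Since $n\le p-1-c$, all the values of $\xi$ are zero.

(ii) Replace $a_v$ by $t^{\phi(v)}a_v$ and $\xi_v$ by $t^{\phi(v)}\xi_v$. Divide the equation for $(Q,z)$ by $t$ to the power $\ell(z)+2\min_Q(\phi-\ell)$. At $t=0$ we get the equation for $(Q',z)$. Injectivity of a linear map is an open condition, so the assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plane-prop}]
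For $m\le6$ apply Lemma \ref{cell-lem}(i) to $Q=\Sigma_m$, which has $3m$ boundary points.

Let $p=9$. Call an interior point $v$ {\it unknown} if we have not yet shown that $\xi_v=0$. By Lemma \ref{cell-lem}(i), a set with at most $8$ unknown points and at least $11$ other points kills its unknown points.

For $m=7$ apply Lemma \ref{cell-lem}(ii) with $\phi=\max(0,2y-x-2)$. The piece $2y-x\le2$ has $20$ points, of which $8$ are unknown. After these are killed, the piece $2y-x\ge2$ has $19$ points, of which $7$ are unknown.

For $m=8,9,10$ use $\phi=\max(0,1-y)$. The piece $y\le1$ has $m-2$ unknown points and $m+3$ other points. The remaining unknown points form the interior of the piece $y\ge1$, which is a translate of $\Sigma_{m-1}$.

For $m=11$ use $\phi=\max(0,1-x,1-y,x+y-10)$. The pieces are the set of interior points, which is a translate of $\Sigma_8$, and three sets of $21$ points each:
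\begin{align*}
Q_1&=\{(x,0):0\le x\le11\}\cup\{(x,1):1\le x\le9\},\\
Q_2&=\{(0,y):0\le y\le11\}\cup\{(1,y):1\le y\le9\},\\
Q_3&=\{(x,11-x):0\le x\le11\}\cup\{(x,10-x):1\le x\le9\}.
\end{align*}
By the case $m=8$, it suffices to show that $Q_1,Q_2,Q_3$ kill the $24$ interior points that they contain.

We apply Lemma \ref{cell-lem}(ii) again. Take the function equal to $11-x-10y$ on $Q_1\setminus\{(9,1)\}$ and to $0$ elsewhere. It vanishes at $(1,1)$ and at $(11,0)$. So we can pass to the collection
$$Q_1\setminus\{(9,1)\},\qquad Q_2\setminus\{(0,0)\},\qquad Q_3.$$
Taken in this order, each of these sets has $8$ unknown points and at least $12$ other points.
\end{proof}

\subsection{Case of $E\times\P^1$}

Here we take $p=4$, so that $\dim W=9$ and $k=20$. We write $S^i$ for $H^0(\P^1,\OO(i))$.

\begin{lem}\label{elliptic-lem}
(i) For a general map $W\to V$ one has $h=0$.

\noindent(ii) If $W$ maps onto $S^3\ot\Pi$, where $\Pi\subset H^0(\LL)$ is a base-point-free pencil, then $h\le175$.
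\end{lem}

\begin{proof}
Let $Y\subset\P(\operatorname{Hom}(W,S^3))$ be the open set of surjective maps. It is homogeneous under $\GL(W)$ and contains a general line. On $Y\times\P^1$ we have the universal kernel bundle $M$. It is an extension of $S^2\ot\OO_Y(1)\boxtimes\OO(-1)$ by the pull-back of $\KK=\ker(W\ot\OO_Y\to S^3\ot\OO_Y(1))$, which has rank $5$ and degree $-4$.

Let $\EE$ be the first direct image of $\La^4M\ot\OO_{\P^1}(-2)$ on $Y$. It is a bundle of rank $175$. A map $W\to V$ for which $W\ot\OO_E\to S^3\ot\LL$ is surjective gives a map $E\to Y$, and $h$ is the number of sections of the pull-back of $\EE$. By \eqref{Koszul-eq} there is an exact sequence
$$0\to\mathcal G\to\EE\to\La^4W\ot\OO_Y.$$
The last map has corank $1$ at every point. The bundle $\mathcal G$ is the direct image of $\La^3M\ot\OO_Y(1)\boxtimes\OO(1)$. It has two graded pieces,
$$\La^3\KK\ot S^1\ot\OO(1)\quad\text{and}\quad\La^2\KK\ot S^2\ot\OO(2).$$
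These are irreducible under $\GL(W)\times\SL_2$ and have degrees $-28$ and $12$.

On a general line, a section of $\EE(-1)$ is a Koszul cycle in $\La^3W\ot S^1$ for a surjection $W\to S^3\ot\C^2$. It vanishes by Lemma \ref{cell-lem}(i), with $|I|=2$ and $|Q|=8$. So on a general line $\EE$ is a sum of line bundles of degree $\le0$. This proves (ii), since in that case $E$ maps onto such a line.

For (i) we claim that $\EE$ has no sections on a sufficiently long general chain of lines. A section on such a chain is determined by its value at one point. So the dimension $n_j$ of the space of sections on a general chain of length $j$ is nonincreasing. Suppose that $n_j=n>0$ for all $j\ge j_0$.

Two general chains of length $j_0$ starting at a point $y$ form a general chain of length $2j_0$. Hence the values at $y$ of their sections span the same subspace of $\EE_y$. These subspaces form an invariant subbundle $\mathcal A\subset\EE$ of rank $n$. Now consider general chains of length $2j_0+1$ with a given middle line, and move one of the two attaching points along this line. We see that $\mathcal A$ is trivial on a general line.

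The image of $\mathcal A_y$ in $\La^4W$ is therefore independent of $y$. It is a proper $\GL(W)$-invariant subspace, so it is zero. Thus $\mathcal A$ is a nonzero invariant subbundle of $\mathcal G$ of degree $0$. But such a subbundle has degree $-28$, $12$ or $-16$. This proves the claim.

For large $b$ it follows that $\EE$ has no sections on a general cycle of $b$ lines. Since $H^1(\OO(1))=0$ on this cycle, it deforms to a smooth elliptic curve of degree $b$ mapping to $Y$. Now (i) follows by semicontinuity.
\end{proof}

By Lemma \ref{rank-lem} we get an admissible section $\sigma_0$ of type $(20,0)$.

\begin{lem}\label{eta-lem}
There is an admissible section $\sigma_t$ of type $(20,t)$ with $t\ge110$.
\end{lem}

\begin{proof}
Write $W'=W''\oplus\C w_0$, and let $c$ be the coordinate along $w_0$. For $u:W'\to V$, the flattening attached to $u+\eps c\,\eta$ has the form $\mu+\eps\nu$, where
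$$\nu(\xi\ot a,\ \xi'\ot a')=(\iota_c\xi\wedge\xi')\,\Phi(\eta,a,a').$$
The entries of $\mu$ have $V$-weight $1$ and $\eta$-weight $0$, and for $\nu$ it is the other way around. By Lemma \ref{regular-lem}, it suffices to find $t\ge110$ and a minor of size $r+t$ whose coefficient of $\eps^t$ is nonzero at some $F\in U^\circ$.

We start with a special choice. Take $\Pi$ as in Lemma \ref{elliptic-lem}(ii), general $f_1,f_2\in S^3\ot\Pi$, and a general $F$. Let $u$ identify $W''$ with a complement to $\langle f_1,f_2\rangle$ in $S^3\ot\Pi$, and let $u(w_0)=0$. Then $r_0:=\rk\mu\ge r-350$.

Let $z,z'$ be homogeneous coordinates on $\P^1$ and let $E_0=\{z=0\}\subset S$. Choose a nonzero $\tau\in H^0(\LL)$. The $2$-form $\eta\wedge d\log(F/z^5\tau)$ has poles only along $C$ and $E_0$. Multiply it by $aa'/(f_1f_2)$ and apply the residue theorem on $f_1=0$ as before. We get
\begin{equation}\label{Q-eq}
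\Phi(\eta,a,a')=5\beta(a,a')+\sum_{x\in\Gamma}c'_x\,a(x)a'(x),
\end{equation}
where $\beta(a,a')$ is the sum of the residues of $\eta aa'/(f_1f_2)$ on $E_0$ at the $b$ zeros of $f_1$. Thus $\beta$ comes from a nondegenerate form on $\C^b$. The image of $H^0(\LL)$ in $\C^b$ is a hyperplane, so $\rk\beta\ge b-2$.

For $y\in S^2\ot\Pi$ the element $\gamma(y)=(zy)\ot z'-(z'y)\ot z$ is a section of $M\ot\OO_{\P^1}(1)$. For $v\in H^0(\LL)$ consider the image $\zeta\in\La^3W''\ot V$ of
$$v\cdot\gamma(y_1)\wedge\gamma(y_2)\wedge\gamma(y_3).$$
At $x\in\Gamma$ its value lies in the third exterior power of the $5$-dimensional space $W''\cap W'_x$. So $w_0\wedge\zeta$ lies in the left and right kernels of $\mu$. For the same reason, the sum over $\Gamma$ in \eqref{Q-eq} contributes nothing to $\nu$ on such elements.

On $E_0$ the element $\zeta$ restricts to $(zy_1\wedge zy_2\wedge zy_3)\ot v$, and $zS^2\ot\Pi$ projects isomorphically onto $W''$. Hence $\nu$ induces on these elements the tensor product of $5\beta$ and the perfect pairing on $\La^3\C^6$. Therefore the matrix $\mu+\eps\nu$ over $\C[[\eps]]$ has $r_0$ elementary divisors of order $0$ and $t_0\ge20(b-2)$ of order $1$. In particular it has a minor of size $r_0+t_0$ and order $t_0$.

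For general $F$, $f_1$, $f_2$ and $u$, the same minor has order $\le t_0$. There are now exactly $r$ elementary divisors of order $0$. Let $t$ be the number of those of order $1$. Every minor of size $r_0+t_0$ has order at least $2(r_0+t_0-r)-t$. Hence
$$t\ge t_0-2(r-r_0)\ge20(b-2)-700\ge110$$
for large $b$. Finally, there is a minor of size $r+t$ and order exactly $t$.
\end{proof}

The section $\sigma_0^{t-110}\sigma_t^{110}$ is admissible of type $(20t,110t)$. By Lemma \ref{Kempf-lem}, this completes the proof of Theorem \ref{section-thm}.

\section{An obstruction to modularity}\label{obstruction-sec}

In this section cohomology of spaces is taken in the classical topology, with rational coefficients.

\subsection{Families of curves over a good moduli space}

The next lemma rests on the convexity of Kempf and Ness \cite{KN}. Compare the retractions in \cite{Neeman}.

\begin{lem}\label{retract-lem}
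Let a reductive group $H$ act on an affine scheme $Z$ of finite type, with a fixed point $z$ and quotient $q:Z\to Z/\!/H$. Let $\CC\to Z$ be an equivariant family of curves. Then over the preimage $Z'$ of a small neighborhood of $q(z)$ there is a class $l\in H^2(\CC_{Z'})$ of positive degree on the fibers, with $l^2=0$. If the fibers are Gorenstein, we can also achieve $c_1(\omega_{\CC/Z})^2=0$ on $\CC_{Z'}$.
\end{lem}

\begin{proof}
Embed $Z$ into a representation of $H$ so that $z=0$. Choose a hermitian norm invariant under a maximal compact subgroup $H_c$, and set $Z_\eps=\{v\in Z:|v|<\eps\}$.

Since $H^2(\CC_z,\OO)=0$, an ample line bundle on $\CC_z$ extends to a relatively ample one over an \'etale neighborhood of $z$. Let $l$ be its class on $\CC_{Z_\eps}$. Since $H^4(\CC_z)=0$, proper base change shows that $l^2=0$ for small $\eps$. The same applies to $c_1(\omega)^2$.

We claim that $H\cdot Z_\eps$ contains a set $Z'$ as in the statement. Otherwise there are $v_i$ with $q(v_i)\to q(0)$ and $m_i=\inf_{h\in H}|hv_i|\ge\eps$. We may assume $|v_i|\le2m_i$. Consider a limit point of the sequence $v_i/m_i$. All homogeneous invariants of positive degree vanish on it, but its orbit avoids the open unit ball. This is impossible.

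Write $H=H_c\exp(\mathfrak p)$. The symmetric space $H_c\backslash H\simeq\mathfrak p$ has nonpositive curvature, and $h\mapsto|hv|^2$ is a convex function on it. Locally on $Z'$ we can choose a constant $h$ with $|hv|<\eps$. Take centers of mass of these choices, weighted by a partition of unity. This gives a continuous map $\xi:Z'\to\mathfrak p$ with $\exp(\xi(v))v\in Z_\eps$.

Acting by $\exp(\xi(v))$ on the fiber over $v$, we get a map $\CC_{Z'}\to\CC_{Z_\eps}$. It is an isomorphism on each fiber and is homotopic in $\CC$ to the inclusion. Pulling back along it proves both assertions.
\end{proof}

\subsection{Contracted linear systems}

Let $X=\ov M_g(\alpha)$.

\begin{prop}\label{obstruction-prop}
Let $\pi:\DD\to B$ be a family of irreducible stable curves over a smooth variety, and let $B_0\subset B$ be a smooth divisor, possibly empty. Let $U^\circ\to B$ be a morphism inducing the family of Section \ref{setup-sec}, with image in $B_0$ if $B_0\ne\emptyset$. Assume that:

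\noindent(a) the map $B\setminus B_0\to\ov\MM_g$ is smooth, and outside a subset of codimension $\ge2$ it lands in an open substack whose coarse space embeds into $X$;

\noindent(b) the rational map $B\dashrightarrow X$ is a morphism, and it maps $U^\circ$ to one point $x$.

\noindent Then $X$ is not a moduli space of Gorenstein curves. In case (P) it is not a moduli space of curves.
\end{prop}

\begin{proof}
Suppose that $\XX$, $\CC$ and $\UU$ are as in the Definition. By (a), the set $Y\subset B\setminus B_0$ of points not mapping to $\UU$ has codimension $\ge2$.

By the slice theorem \cite[Thm.\ 4.12]{AHR}, the base change of $\XX$ to some \'etale neighborhood of $x$ has the form $[Z/H]\to Z/\!/H$. Here $Z$ is affine, $H$ is reductive, and there is a fixed point over $x$. So over a small neighborhood $X'$ of $x$, the stack is $[Z'/H]$, with $Z'$ as in Lemma \ref{retract-lem}.

\smallskip
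\noindent{\it Step 1: a $2$-connected neighborhood.} Replacing $B$ by $B\times U^\circ$, we may assume that $U^\circ$ is a subvariety of $B$. The total space $\cS=\pi^{-1}(U^\circ)$ is open in
$$\ov\cS=\{(s,F)\in S\times U:F(s)=0\},$$
which is a vector bundle over $S$. So $\cS$ is smooth. It is cut out by a regular sequence in $\DD$, and also in $\pi^{-1}(B_0)$ if $B_0\ne\emptyset$. After shrinking $B$ we may thus assume that $\DD$ and $\pi^{-1}(B_0)$ are smooth.

Let $\hat B$ be the real oriented blow-up of $B$ along $B_0$. Both $\hat B$ and $\hat\DD=\DD\times_B\hat B$ are manifolds with boundary. Circle bundles on $U^\circ$ are trivial, so $U^\circ$ lifts to a submanifold of $\hat B$. Choose a tubular neighborhood $\hat\Omega$ of it which maps to $X'$. Let $\Omega\subset B\setminus B_0$ be the interior of $\hat\Omega$, and set $\Omega'=\Omega\setminus Y$. Then $\Omega$ and $\Omega'$ are $2$-connected.

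A manifold with boundary is homotopy equivalent to its interior. So we have compatible ring homomorphisms
\begin{equation}\label{sp-eq}
H^*(\DD_\Omega)\to H^*(\cS),\qquad H^*(\Omega)\to H^*(U^\circ).
\end{equation}

\noindent{\it Step 2: a relation over $\Omega'$.} The map $\Omega'\to[Z'/H]$ gives a principal $H$-bundle over $\Omega'$, over which $\DD$ is pulled back from $\CC_{Z'}$. Let $H'$ be the derived group of the identity component of $H$. The identity component of $H/H'$ is a torus and $\Omega'$ is $2$-connected. So the bundle reduces topologically to an $H'$-bundle $P\to\Omega'$.

We have $H^1(H')=H^2(H')=0$. The Leray spectral sequence shows that $H^2(\DD_{\Omega'})\simeq H^2(\DD_P)$. It also shows that the kernel of $H^4(\DD_{\Omega'})\to H^4(\DD_P)$ consists of the transgressions of $H^3(H')$, which come from $\Omega'$. By Lemma \ref{retract-lem} we get a class $l\in H^2(\DD_{\Omega'})$, of some degree $n>0$ on the fibers, such that
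$$l^2\in\pi^*H^4(\Omega').$$
In the Gorenstein case we take $l=c_1(\omega_\pi)$.

\smallskip
\noindent{\it Step 3: extension across $Y$.} Since $\DD$ is smooth and $\pi^{-1}(Y)$ has codimension $\ge2$, the class $l$ extends uniquely to $\DD_\Omega$. By the projection formula, $l^2-\frac1n\pi^*\pi_*(l^3)$ vanishes over $\Omega'$. So it is a locally finite combination of the classes of the components of $\pi^{-1}(Y)$ of codimension $2$. As $\pi$ is flat with integral fibers, these are pull-backs of the classes of components of $Y$. Thus $l^2\in\pi^*H^4(\Omega)$. By \eqref{sp-eq} we get the relation $l^2\in\pi^*H^4(U^\circ)$ on $\cS$.

\smallskip
\noindent{\it Step 4: the contradiction.} We have $H^2(\cS)=H^2(S)$, and we claim that $H^4(S)\to H^4(\cS)$ is injective. Its kernel is spanned by the classes in $\ov\cS$ of the components of $\ov\cS\setminus\cS$ of codimension $2$. Non-integral curves occur only in codimension $\ge3$. So these classes are pulled back from $H^4(U)=0$, which proves the claim.

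Thus $l$ comes from a class on $S$ with $l\cdot C=n$. In particular $l^3=0$, so the projection formula gives $l^2=\frac1n\pi^*\pi_*(l^3)=0$ on $\cS$, and hence on $S$. On $\P^2$ a nonzero class cannot have square zero. In the Gorenstein case $l=c_1(L)$, and $L^2>0$.
\end{proof}

\subsection{Canonical models}

To check condition (a) we use the following observation. Here $\theta$ is the section from Theorem \ref{section-thm}.

\begin{lem}\label{embedding-lem}
Let $D$ be an effective divisor of class $a\la-\sum b_i\de_i$ with $a<s_0b_0$. Then for some $s_1<s_0$ there is an effective divisor $D_1$, of class a positive multiple of $s_1\la-\de$, which coincides with $D$ where $\theta\ne0$. For $s_1<s\le s_0$ the class $s\la-\de$ is big, and the map defined by its sufficiently divisible multiples is an embedding on $\ov M_g\setminus D_1$.
\end{lem}

\begin{proof}
Take $D_1=D+j\operatorname{div}(\theta)+\sum_{i\ge1}(b_i-b_0)\de_i$ with $j$ large. It is effective because $\theta$ vanishes on $\Delta_i$ for $i\ge1$. The class $s\la-\de$ is a positive combination of $D_1$ and the ample class $12\la-\de$.
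\end{proof}

\begin{thm}\label{main-thm}
(i) For $7\le d\le14$ and $g=\binom{d-1}2$, the variety $\ov M_g\bigl(\frac{14-d}{6(d-1)}\bigr)$ is not a moduli space of curves. For $d=14$ this variety is the canonical model of $\ov M_{78}$.

\noindent(ii) For all sufficiently large $b$, the canonical model of $\ov M_{4b+1}$ is not a moduli space of Gorenstein curves.
\end{thm}

\begin{proof}
The variety $X$ in question is the model defined by $s_0\la-\de$, in case (P) and in case (E) respectively. Let $B\subset\Fr$ be the open set of framed irreducible curves at which $\theta\ne0$, and let $B_0=\emptyset$. Such framed curves have no automorphisms, so $B$ is a smooth variety. The map $B\to X$ is regular. It is constant on $U^\circ$, because $s_0\la-\de$ has degree zero on $T$.

By Proposition \ref{obstruction-prop} and Lemma \ref{embedding-lem}, it remains to find two effective divisors with $a<s_0b_0$ and with no common component.

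For odd $g$, Farkas \cite[Cor.\ 0.3]{Farkas} constructs a divisor with $a/b_0<6+16/(g-1)$ whose stable base locus has codimension $\ge2$. This bound is less than $s_0$ in case (E), and also for $d=7,8,11,12$.

For $g=2n$, consider the curves having a pencil of degree $n+1$ with two ramification points in one fiber, or with a triple ramification point. They form two irreducible divisors, with $a/b_0$ equal to
$$\frac{3(6n-1)(n+3)}{3n^2+4n-1}\quad\text{and}\quad\frac{2(6n-1)(n+4)}{2n^2+4n-1}$$
(see \cite[Thm.\ 1.1 and Sec.\ 6]{GK} and \cite{Harris}). For $d=9,10,13,14$ we have $n=14,18,33,39$. In each case the two numbers are distinct and less than $s_0$. For example, for $g=78$ they are $6.22\ldots$ and $6.26\ldots$, while $s_0=6.5$.
\end{proof}

\subsection{The flip of plane sextics}

Now let $d=6$. Then $g=10$ and $s_0=15/2$, which corresponds to $\alpha=4/15$.

\begin{thm}\label{flip-thm}
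There is $\alpha_1<4/15$ such that $\ov M_{10}(\alpha)$ is not a moduli space of curves for any $\alpha\in(\alpha_1,4/15]$.
\end{thm}

Embed $S=\P^2$ into $\P^9$ by $L=\OO(3)$. The linear system $P=|\OO(6)|$ becomes a subvariety of the Hilbert scheme of $\P^9$. Set $G=\PGL(V)$ and $\Pi=G\cdot P$.

\begin{lem}\label{sextic-lem}
(i) The Hilbert scheme is smooth along $\Pi$. The normal bundle of $\Pi$ restricts to $N\ot\OO(-1)$ on $P$, where $N$ is the adjoint representation of $\SL_3$.

\noindent(ii) In an invariant neighborhood of $\Pi$ there is an invariant effective divisor which has degree $-2e<0$ on $P$, multiplicity $2e$ along $\Pi$, and leading term $q^e$, where $q$ is the Killing form on $N$.
\end{lem}

\begin{proof}
Let $\HH$ be the Hilbert scheme.

(i) Let $\NN$ be the normal bundle of $S$ in $\P^9$. The Euler sequence shows that $H^1(\NN)=0$ and that $\operatorname{Lie}G$ surjects onto $H^0(\NN)$. The middle term of
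$$0\to\NN^*\ot L\to\Omega_{\P^9}(1)|_S\to\Omega_S(3)\to0$$
has no cohomology. By Serre duality $H^2(\NN(-C))=0$, and $N:=H^1(\NN(-C))$ is dual to the adjoint representation $H^0(\Omega_S(3))$.

The normal bundle of any $C\in P$ in $\P^9$ is an extension of $\NN|_C$ by $\OO_C(C)$. Hence it has no $H^1$. The quotient of its space of sections by the tangent space to $\Pi$ is $H^1(\NN\ot\mathcal I_C)$. As $C$ varies, these spaces form the bundle $N\ot\OO(-1)$.

(ii) The ideal of any $C\in P$ is generated by the $27$ quadrics containing $S$ and one more quadric, and $C$ is projectively normal. So for $C'$ near $P$, the linear syzygies among the quadrics containing $C'$ form a subspace $\gamma(C')\subset\Sym^2V\ot V$ of constant dimension. For $C\in P$ the extra quadric does not occur in any linear syzygy. Thus $\gamma$ is constant on $P$, equal to the space of linear syzygies of $S$.

The quadrics containing $S$ form an irreducible representation of $\SL_3$, so they are spanned by those occurring in these syzygies. Hence $\gamma(C')=\gamma(C)$ implies $C'\subset S$. It follows that $P$ is a connected component of a fiber of $\gamma$.

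Let $\ov\HH$ be the normalized closure of the graph of $\gamma$, taken over the component of $\HH$ containing $P$. It coincides with $\HH$ near $\Pi$. Let $c:\ov\HH\to Y$ be the Stein factorization of the map to the Grassmannian. Then $P$ is the fiber of $c$ over a point $y$ with stabilizer $\PGL_3$. This stabilizer lies in no proper parabolic subgroup of $G$. By \cite[Cor.\ 5.1]{Kempf}, $y$ is semistable for the Pl\"ucker bundle, and its orbit is closed in an invariant affine neighborhood $Y'$. So $\Pi$ is closed in $\HH'=c^{-1}(Y')$, and it is a bundle over the affine variety $Gy$ with fiber $P$.

Let $\mathcal J$ be the ideal of $\Pi$. Taking a negative power of the polarization of $\HH$, choose a $G$-linearized line bundle $\mathcal P$ of degree $-2e<0$ on $P$. The restriction of $\mathcal J^i\mathcal P/\mathcal J^{i+1}\mathcal P$ to $P$ is $\Sym^iN^*\ot\OO(i-2e)$. So these sheaves have no $H^1$ on $\Pi$. By the theorem on formal functions, the map
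$$H^0(\HH',\mathcal J^{2e}\mathcal P)\to H^0(\Pi,\mathcal J^{2e}\mathcal P/\mathcal J^{2e+1}\mathcal P)$$
is surjective. It is then surjective on $G$-invariants. The invariants in the target are $(\Sym^{2e}N^*)^{\SL_3}$, so $q^e$ lifts to an invariant section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flip-thm}]
A small invariant neighborhood $\HH^\circ$ of $T$ in the Hilbert scheme consists of canonically embedded irreducible stable curves at which $\theta\ne0$. The stack $[\HH^\circ/G]$ is open in $\ov\MM_{10}$. Let $D$ be the closure in $\ov\MM_{10}$ of the divisor from Lemma \ref{sextic-lem}(ii). It has negative degree on $T$, which means that $a<s_0b_0$. Let $D_1$ and $s_1$ be as in Lemma \ref{embedding-lem}, with $s_1$ close to $s_0$. Set $\alpha_1=2-13/s_1$.

Let $s_1<s\le s_0$. A sufficiently divisible multiple of $s\la-\de$ is the class of $jD_1+j'\operatorname{div}(\theta)$, with $j,j'\ge0$. It has degree $-2ej$ on $T$. By Lemma \ref{sextic-lem}(i), each of its sections vanishes to order $\ge2ej$ along $\Pi$. The term of order $2ej$ is an element of $\Sym^{2ej}N^*$, constant along $T$. For one of the sections this term is $q^{ej}$.

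Let $B$ be the blow-up of $\HH^\circ$ along $\Pi$, with the strict transform of $D$ removed, and let $B_0$ be the exceptional divisor. Choose $n\in\P(N)$ with $q(n)\ne0$. By the previous paragraph, the map from $B$ to the model defined by $s\la-\de$ is regular, and it is constant on $T\times\{n\}\subset B_0$. Also, $B\setminus B_0$ maps smoothly to the complement of $D_1$. So Proposition \ref{obstruction-prop} applies to the map $U^\circ\to T\times\{n\}$.
\end{proof}

\begin{rem}
The point of view of \cite{LP} suggests what takes the place of a curve in Theorems A and C. For a plane curve $C$ of degree $d$, the $\operatorname{Ext}$-algebra of $\OO_C\oplus\OO_C(1)\oplus\OO_C(2)$ does not depend on the equation $F$. The trivial $A_\infty$-structure on it corresponds to $F=0$, that is, to $\P^2$ with the sheaf of dg-algebras $\OO\oplus\OO(-d)[1]$. This dg-scheme plays the role of the elliptic $n$-fold curve, but its support is a surface. We do not know whether the canonical model can be described by objects of this kind.

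On $E\times\P^1$ the class of a fiber has square zero. So our argument leaves open whether non-Gorenstein curves suffice to describe the canonical model in large genus.
\end{rem}

\begin{thebibliography}{BCHM}

\bibitem[AFS]{AFS} J. Alper, M. Fedorchuk, D. Smyth, {\it Singularities with $\mathbb G_m$-action and the log minimal model program for $\ov M_g$}, arXiv:1010.3751.

\bibitem[AFS2]{AFS2} J. Alper, M. Fedorchuk, D. Smyth, {\it Second flip in the Hassett--Keel program: projectivity}, IMRN (2017).

\bibitem[AHR]{AHR} J. Alper, J. Hall, D. Rydh, {\it A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

\bibitem[AHL]{AHL} J. Alper, D. Halpern-Leistner, {\it The intrinsic approach to moduli theory}, arXiv:2603.21412.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, {\it Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

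\bibitem[CH]{CH} M. Cornalba, J. Harris, {\it Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'ENS 21 (1988).

\bibitem[DZ]{DZ} P. De Poi, F. Zucconi, {\it Gonality, apolarity and hypercubics}, arXiv:0802.0705.

\bibitem[DFS]{DFS} A. Deopurkar, M. Fedorchuk, D. Swinarski, {\it Toward GIT stability of syzygies of canonical curves}, arXiv:1401.6101.

\bibitem[F]{Farkas} G. Farkas, {\it Rational maps between moduli spaces of curves and Gieseker--Petri divisors}, J. Algebraic Geom. 19 (2010), arXiv:0708.4188.

\bibitem[FJ]{FJ} M. Fedorchuk, D. Jensen, {\it Stability of 2nd Hilbert points of canonical curves}, arXiv:1111.5339.

\bibitem[GK]{GK} G. van der Geer, A. Kouvidakis, {\it The class of a Hurwitz divisor on the moduli of curves of even genus}, Asian J. Math. 16 (2012), arXiv:1005.0969.

\bibitem[G]{Green} M. Green, {\it Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. 19 (1984).

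\bibitem[Har]{Harris} J. Harris, {\it On the Kodaira dimension of the moduli space of curves, II: The even genus case}, Invent. Math. 75 (1984).

\bibitem[Has]{Has} B. Hassett, {\it Classical and minimal models of the moduli space of curves of genus two}, Progr. Math. 235 (2005).

\bibitem[HH]{HH} B. Hassett, D. Hyeon, {\it Log minimal model program for the moduli space of stable curves: the first flip}, Ann. of Math. 177 (2013).

\bibitem[HL]{HL} D. Hyeon, Y. Lee, {\it Log minimal model program for the moduli space of stable curves of genus three}, arXiv:math/0703093.

\bibitem[IR]{IR} A. Iliev, K. Ranestad, {\it Canonical curves and varieties of sums of powers of cubic polynomials}, J. Algebra 246 (2001).

\bibitem[K]{Kempf} G. Kempf, {\it Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem[KN]{KN} G. Kempf, L. Ness, {\it The length of vectors in representation spaces}, Lecture Notes in Math. 732 (1979).

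\bibitem[LO]{LO} J. M. Landsberg, G. Ottaviani, {\it Equations for secant varieties of Veronese and other varieties}, Ann. Mat. Pura Appl. 192 (2013).

\bibitem[LP]{LP} Y. Lekili, A. Polishchuk, {\it A modular compactification of $\MM_{1,n}$ from $A_\infty$-structures}, arXiv:1408.0611.

\bibitem[N]{Neeman} A. Neeman, {\it The topology of quotient varieties}, Ann. of Math. 122 (1985).

\bibitem[S]{Smyth} D. Smyth, {\it Modular compactifications of $M_{1,n}$ II}, arXiv:1005.1083.

\bibitem[TV]{TV} L. Tasin, F. Viviani, {\it The Hassett--Keel program via $\Theta$-stability}, arXiv:2608.14099.

\end{thebibliography}

\end{document}
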